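\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\Dt{{\Delta t}}
\def\U{{\mathcal U}}
\def\B{{\mathcal B}}
\def\Sy{{\mathfrak S}}
\def\bp{{\mathbf p}}
\def\bq{{\mathbf q}}
\def\br{{\mathbf r}}
\def\bw{{\mathbf w}}
\def\uapp{u^\eps_{\rm app}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\Op}{Op}
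\numberwithin{equation}{section}

\begin{document}

\title[Collision of WKB states for NLS]{On the collision of two WKB states for
nonlinear Schr\"odinger equations in the semi-classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-phase solutions of one-dimensional defocusing Schr\"odinger
equations in the semi-classical limit. The nonlinearity is of order one, and the
equation need not be integrable. We justify Whitham's modulation equations, with
an expansion of the wave function to all orders. The data are smooth but not
necessarily analytic, and the result holds as long as the solution of the
modulation equations is smooth and the relative velocity of the two phases
exceeds a threshold independent of the Planck constant. Vacuum is allowed, so we
can follow the whole collision of two compactly supported WKB states: they
interfere, and then emerge as two WKB states, up to $O(\eps^\infty)$. We also
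show that in the two-phase regime, time splitting cannot compute quadratic
observables with a time step independent of the Planck constant.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We are interested in the behavior as $\eps\to0$ of the solution to
\begin{equation}\label{eq:nls}
 i\eps\d_tu^\eps+\frac{\eps^2}{2}\d_x^2u^\eps=f(|u^\eps|^2)u^\eps,
 \quad (t,x)\in[0,T]\times\R,
\end{equation}
where $f\in C^\infty([0,\infty);\R)$. Our main example of initial data is a sum
of two WKB states,
\begin{equation}\label{eq:ci}
 u^\eps(0,x)=a_0^{\rm in}(x)e^{i\phi_0^{\rm in}(x)/\eps}
 +a_1^{\rm in}(x)e^{i\phi_1^{\rm in}(x)/\eps},
\end{equation}
with smooth real amplitudes whose supports are compact and disjoint. Such a sum
is itself a WKB state $ae^{i\phi/\eps}$. When $f'>0$, the solution keeps this form
as long as the associated compressible Euler equations have a smooth solution:
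see Grenier \cite{Gr}, and also \cite{Ge,AC,CR}. The analysis of time splitting
by Carles and Gallo \cite{CG}, which follows \cite{Ca13}, rests on this single
phase structure. They prove that for analytic data the numerical solution shares
it on a short time interval, and they deduce that quadratic observables can be
computed with a time step independent of $\eps$.

This structure does not last. If the two states in \eqref{eq:ci} move towards
each other, they meet after a time independent of $\eps$, and fringes of
wavelength of order $\eps$ appear in the density. Since the nonlinear potential
is of order one, all the harmonics of the fringes are generated, and they modify
the phases at leading order. Following Whitham \cite{Wh}, one expects the
solution to be a modulated periodic wave, whose parameters solve an averaged
first order system.

Rigorous results are available in the following situations. For the cubic
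equation, inverse scattering gives access to the solution after the breakdown of
the Euler equations \cite{JLM,Je}. In the weakly nonlinear regime, where $f$ is
replaced by $\eps f$, the phases do not feel the nonlinearity, and multiphase
expansions are justified in \cite{CDS}; see \cite{SL} for numerical methods.
Without this factor $\eps$, Carles \cite{Ca23} proves a superposition principle
for data like \eqref{eq:ci}, on a time interval where the supports remain
disjoint. Whitham's equations have been justified for modulations of plane waves,
whose modulus is constant: see \cite{DS,BKS} for analytic data and \cite{BKZ} for
Sobolev data. For waves with a non-constant modulus, their relation with the
linearized problem is studied in \cite{BNR,AR}. We are not aware of a
justification for such waves at the nonlinear level, for a non-integrable
Schr\"odinger equation. Our goal is to give one, in a form which covers the
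collision of the two states in \eqref{eq:ci}.

We need some notation. Let $\T=\R/2\pi\Z$, $D=-i\d_\theta$ and
$\langle U,U'\rangle=\frac1{2\pi}\RE\int_\T U\overline{U'}d\theta$. We write
$v_j=\d_x\phi_j$ and $k=v_1-v_0$. If $\phi_j=v_jx-(v_j^2/2+h_j)t$ with constants
$v_j,h_j$, then $e^{i\phi_0/\eps}U((\phi_1-\phi_0)/\eps)$ solves \eqref{eq:nls}
exactly when
\begin{equation}\label{eq:wave}
 \frac{k^2}{2}D(D-1)U+f(|U|^2)U=h_0(1-D)U+h_1DU .
\end{equation}
For $a=(a_0,a_1)$ in a bounded set and $k$ large, Lemma~\ref{lem:waves} below
provides a solution $\U(a,k;\theta)=a_0+a_1e^{i\theta}+O(k^{-2})$, normalized by
\begin{equation}\label{eq:actions}
 \langle(1-D)\U,\U\rangle=\rho_0:=|a_0|^2,\qquad
 \langle D\U,\U\rangle=\rho_1:=|a_1|^2 .
\end{equation}
With $F(\rho)=\int_0^\rho f$, its internal energy, and the limit of this energy
as $k\to\infty$, are
\begin{align*}
 e(\rho_0,\rho_1,k)&=\frac{k^2}{2}\langle D(D-1)\U,\U\rangle
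 +\frac1{2\pi}\int_\T F(|\U|^2)d\theta,\\
 e_\infty(\rho_0,\rho_1)&=\frac1{2\pi}\int_\T F(|a_0+a_1e^{i\theta}|^2)d\theta .
\end{align*}
Whitham's equations form a two-fluid system. With
$\mathcal H=\frac12\rho_0v_0^2+\frac12\rho_1v_1^2+e$, they read
\begin{equation}\label{eq:W0}
 \d_t\phi_j+\d_{\rho_j}\mathcal H=0,\qquad
 \d_t\rho_j+\d_x\left(\d_{v_j}\mathcal H\right)=0,\qquad j=0,1 .
\end{equation}
We will see that $\d_ke=\rho_0\rho_1g$ with $g$ smooth. In order to allow vacuum,
we set $\tilde v_0=v_0-\rho_1g$, $\tilde v_1=v_1+\rho_0g$, and write
\eqref{eq:W0} for real amplitudes:
\begin{equation}\label{eq:W}
 \left\{
 \begin{aligned}
  &\d_t\phi_j+\frac12v_j^2+\d_{\rho_j}e=0,\\
  &\d_ta_j+\tilde v_j\d_xa_j+\frac12a_j\d_x\tilde v_j=0,\qquad j=0,1 .
 \end{aligned}\right.
\end{equation}
A solution is called \emph{smooth} if $(a,v)$ is the sum of a constant and of an
element of $C^\infty([0,T];H^\infty(\R))$, where $H^\infty=\cap_sH^s$. The
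amplitudes will take their values in a compact set $\mathcal A\subset\R^2$ on
which the equation is defocusing, in the sense that
\begin{equation}\label{eq:D}
 \d_{\rho_j}^2e_\infty(a_0^2,a_1^2)>0,\quad \forall a\in\mathcal A,\quad j=0,1 .
\end{equation}

\begin{theorem}\label{theo:main}
Assume \eqref{eq:D}. There exists $k_*$, depending only on $f$ and $\mathcal A$,
with the following property. Let $(a,\phi)$ be a smooth solution to \eqref{eq:W}
on $[0,T]$, such that $a\in\mathcal A$ and $k\ge k_*$ everywhere. Then there
exist $\eps_0,C>0$ and, for $\eps\in(0,\eps_0]$, a function
\begin{equation*}
 \uapp(t,x)=e^{i\phi_0^\eps(t,x)/\eps}\,
 U^\eps\Big(t,x,\frac{\phi_1^\eps(t,x)-\phi_0^\eps(t,x)}{\eps}\Big)
\end{equation*}
for which the following holds.\\
$1.$ For all $s$, $U^\eps-\U(a,k)=O(\eps)$ in $C([0,T];H^s(\R\times\T))$, and
$\phi_j^\eps-\phi_j=O(\eps^2)$ in $C([0,T];H^s(\R))$. Moreover,
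$\phi^\eps_j(0)=\phi_j(0)$.\\
$2.$ At any time $t$ such that $a_0(t)a_1(t)\equiv0$,
\begin{equation*}
 \uapp(t)=a_0^\eps(t)e^{i\phi_0^\eps(t)/\eps}+a_1^\eps(t)e^{i\phi_1^\eps(t)/\eps},
\end{equation*}
where $a_j^\eps=a_j+O(\eps)$ in $H^\infty$,
$\supp a_j^\eps(t)\subset\supp a_j(t)$ and $a_j^\eps(0)=a_j(0)$.\\
$3.$ If $\|u^\eps(0)-\uapp(0)\|_{H^1}\le\eps^5$, then \eqref{eq:nls} has a unique
solution $u^\eps$ in $\uapp+C([0,T];H^1)$, and
\begin{equation*}
 \sup_{t\in[0,T]}\Big\|u^\eps-e^{i\phi_0/\eps}\,
 \U\Big(a,k;\frac{\phi_1-\phi_0}{\eps}\Big)\Big\|_{L^2\cap L^\infty}\le C\eps .
\end{equation*}
If $u^\eps(0)=\uapp(0)$, then $u^\eps-\uapp=O(\eps^N)$ in $C([0,T];H^s)$ for all
$N$ and $s$.
\end{theorem}

\begin{example}
If $F(\rho)=\rho^p$ with $p$ an integer, then
$e_\infty=\sum_q\binom pq^2\rho_0^q\rho_1^{p-q}$. So \eqref{eq:D} holds on every
compact set if $f$ is a polynomial with nonnegative coefficients and $f'(0)>0$,
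as for the cubic--quintic equation. For $f(\rho)=\lambda\rho^\sigma$, with
$\lambda>0$ and $\sigma\ge2$ an integer, it holds on every compact set which
avoids the origin. For any $f$ with $f'(0)>0$, it holds near the origin.
\end{example}

Neither the amplitudes nor the time $T$ are assumed to be small, and $k$ stays
fixed while $\eps\to0$. The first consequence concerns the position density
$\rho^\eps=|u^\eps|^2$ and the current density
$J^\eps=\eps\IM(\overline u^\eps\d_xu^\eps)$.

\begin{corollary}\label{cor:obs}
In the third point of Theorem~\ref{theo:main}, for every
$\varphi\in C_c^\infty(\R)$ and uniformly in $t\in[0,T]$,
\begin{equation*}
 \int(\rho^\eps-\rho_0-\rho_1)\varphi\,dx=O(\eps),\qquad
 \int(J^\eps-\rho_0v_0-\rho_1v_1)\varphi\,dx=O(\eps).
\end{equation*}
\end{corollary}

When the amplitudes overlap initially, the data have to be prepared. By the
second point of the theorem, no preparation is needed for \eqref{eq:ci}.

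\begin{corollary}[Collision]\label{cor:collision}
Let $a_j^{\rm in},\varphi_j\in C_c^\infty(\R;\R)$, with
$\supp a_1^{\rm in}\subset(-b,0)$ and $\supp a_0^{\rm in}\subset(0,b)$. Assume
that \eqref{eq:D} holds on $\{|a_j|\le\|a_j^{\rm in}\|_{L^\infty},\ j=0,1\}$. Set
\begin{equation*}
 \phi_0^{\rm in}=-cx+\varphi_0,\qquad \phi_1^{\rm in}=cx+\varphi_1,\qquad T=b/c .
\end{equation*}
If $c$ is large enough, independently of $\eps$, then \eqref{eq:W} has a smooth
solution on $[0,T]$ with these data, and the solution to
\eqref{eq:nls}--\eqref{eq:ci} satisfies all the estimates of
Theorem~\ref{theo:main}. At time $T$ the two states have crossed:
\begin{equation*}
 u^\eps(T)=a_0^\eps(T)e^{i\phi_0^\eps(T)/\eps}+a_1^\eps(T)e^{i\phi_1^\eps(T)/\eps}
 +O(\eps^\infty)\quad\text{in }H^\infty,
\end{equation*}
with $\supp a_0^\eps(T)\subset(-b,0)$ and $\supp a_1^\eps(T)\subset(0,b)$.
\end{corollary}

Thus the harmonics created during the collision disappear when it ends, up to
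$O(\eps^\infty)$, whether or not the equation is integrable.

We finally return to time splitting. Let $X_\eps^t=e^{i\eps t\d_x^2/2}$ and
$Y_\eps^tw=we^{-itf(|w|^2)/\eps}$. The conclusion of \cite{CG} on quadratic
observables has no analogue for two-phase states, even with Gaussian amplitudes:
a single Lie--Trotter step expels all the mass.

\begin{proposition}\label{prop:split}
In Theorem~\ref{theo:main}, assume that $f'>0$, that $a(0)\in H^\infty$, and that
$a_0(0)a_1(0)\ne0$ almost everywhere. Then for all fixed $\Dt>0$ and $R>0$,
\begin{equation*}
 \big\|X_\eps^{\Dt}Y_\eps^{\Dt}\uapp(0)\big\|_{L^2(-R,R)}\to0
 \quad\text{as }\eps\to0 .
\end{equation*}
\end{proposition}

\begin{remark}
The condition $k\ge k_*$ keeps the periodic waves away from the soliton limit. In
particular, we do not treat the dispersive shock which follows a gradient
catastrophe. The restriction to one space dimension is essential in our proof,
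and it is natural: in higher dimensions, plane periodic waves of small amplitude
are spectrally unstable \cite{AR}.
\end{remark}

\section{Overview of the proof}\label{sec:overview}

We construct an approximate solution with an $O(\eps^\infty)$ residual, and we
prove that the linearized equation around it amplifies errors by at most
$C/\eps$. This general scheme is classical; see \cite{CR} for the case of one
phase. The difficulty is the linear estimate, since Gronwall's lemma only gives
$e^{Ct/\eps}$.

For one phase, the linear estimate follows from the positivity of a modulated
energy, or from Grenier's symmetric system. For two phases, measure the frequency
$\xi$ so that the two states sit at $\xi=0$ and $\xi=1$. The kinetic part of the
modulated energy then has the symbol $k^2\omega(\xi)$, with
\begin{equation*}
 \omega(\xi)=\frac12\xi(\xi-1),
\end{equation*}
which is negative between the two states. In the cubic case, positivity can be
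restored by a higher conservation law \cite{GP}. No such law is available here.

Growth can only come from the terms of the linearized equation which involve the
conjugate $\overline w$ of the perturbation. They couple two frequencies
$\xi,\xi'$ with $\xi+\xi'=m\in\Z$, and
\begin{equation}\label{eq:res}
 \omega(\xi)+\omega(\xi')=\frac14\left((\xi-\xi')^2+m(m-2)\right).
\end{equation}
This vanishes only if $\xi,\xi'\in\{0,1\}$. Gallay and H\u ar\u agu\c s \cite{GH}
used this absence of resonances to prove the spectral stability of small periodic
waves of the cubic equation. We use it in Section~\ref{sec:normal} to remove the
conjugate terms away from $\xi=0$ and $\xi=1$. A remainder $O(k^{-N})$ would
still allow a growth $e^{Ck^{-N}t/\eps}$, so the normal form has to converge. We
obtain it by a fixed point argument in an algebra of two-scale symbols, which are
a form of the operator-valued symbols used for Bloch electrons \cite{PST}.

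There remains a $4\times4$ matrix, which depends on a Floquet exponent $\eta$. It
has Jordan blocks at $\eta=0$, because the two phases can be shifted, and it
degenerates further at vacuum. Even an $O(\eps)$ error in this matrix could be
fatal. We adapt Grenier's idea of adding the phases to the unknowns. This lifts
the matrix to a $6\times6$ matrix, and we show that the lift has a symmetrizer
which is smooth up to $\eta=0$ and up to vacuum. Errors of size $O(\eps)$ then
become harmless. The algebraic lemma behind this step also symmetrizes
\eqref{eq:W}.

The tools are gathered in Section~\ref{sec:technical}. Sections~\ref{sec:waves}
and~\ref{sec:approx} deal with the periodic waves and the approximate solution.
The linear estimate is proved in Section~\ref{sec:fundamental}, and the proofs
are completed in Section~\ref{sec:end}.

\section{Technical background}\label{sec:technical}

We often use two facts. A smooth function which vanishes on $\{a_j=0\}$ is the
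product of $a_j$ and a smooth function. A smooth function which is even in $a_0$
and in $a_1$ is a smooth function of $(a_0^2,a_1^2)$ \cite{Wy}. Both hold with
parameters.

A \emph{symmetrizer} of a real matrix $A$ is a symmetric positive definite matrix
$S$ such that $SA$ is symmetric. For first order systems with a smooth
symmetrizer, we use the standard theory in Sobolev spaces \cite{BS}: local
existence and energy estimates in the quasilinear case, global existence and
uniqueness in $H^\infty$ in the linear case.

\begin{lemma}\label{lem:sym}
Let $n\ge1$ and $C_0>1$. There exists $\delta_*>0$ with the following property.
Let $\mathbb V=\diag(\nu_0I_n,\nu_1I_n)$ with $\nu_0\ne\nu_1$, and let
$\mathbb J=\diag(\mathbb J_0,\mathbb J_1)$ and $\mathbb H$ be real symmetric
matrices of size $2n$. Assume that $|\mathbb H|\le C_0$, that the two diagonal
blocks of $\mathbb H$ are bounded below by $1/C_0$, and that
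$|\mathbb J|\le\delta_*|\nu_1-\nu_0|$. Then $\mathbb V+\mathbb H\mathbb J$ has a
symmetrizer, which is a smooth function of $\mathbb H$ and
$\mathbb J/(\nu_1-\nu_0)$.
\end{lemma}

\begin{proof}
Subtracting $\nu_0I$ and dividing by $\nu_1-\nu_0$, we may assume that $\nu_0=0$
and $\nu_1=1$. Let $K$ be antisymmetric, with zero diagonal blocks. Since
$\mathbb J$ commutes with $\mathbb V$ and
$\mathbb Je^{K\mathbb J}=e^{\mathbb JK}\mathbb J$, we have
\begin{gather*}
 e^{-K\mathbb J}(\mathbb V+\mathbb H\mathbb J)e^{K\mathbb J}
 =\mathbb V+\widetilde{\mathbb H}\mathbb J,\\
 \widetilde{\mathbb H}=e^{-K\mathbb J}\mathbb He^{\mathbb JK}
 +\int_0^1e^{-rK\mathbb J}[\mathbb V,K]e^{r\mathbb JK}dr .
\end{gather*}
The matrix $\widetilde{\mathbb H}$ is symmetric, because
$(e^{\mathbb JK})^T=e^{-K\mathbb J}$. For $\mathbb J=0$ it equals
$\mathbb H+[\mathbb V,K]$, and $K\mapsto[\mathbb V,K]$ is an isomorphism onto the
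symmetric matrices with zero diagonal blocks. By the implicit function theorem,
for small $\mathbb J$ we can choose $K$ so that $\widetilde{\mathbb H}$ is block
diagonal and close to the block diagonal part of $\mathbb H$. Then
$\widetilde{\mathbb H}$ is positive and commutes with $\mathbb V$, so
$\widetilde{\mathbb H}^{-1}$ symmetrizes
$\mathbb V+\widetilde{\mathbb H}\mathbb J$. We take
$S=(e^{-K\mathbb J})^T\widetilde{\mathbb H}^{-1}e^{-K\mathbb J}$.
\end{proof}

Let $D_y=-i\d_y$ and $\op(A)=A(y,\eps D_y)$. For operators, $O(\eps)$ refers to
the norm on $L^2$. By the Calder\'on--Vaillancourt theorem and the symbolic
calculus \cite[Chapter~4]{Zw}, there is an integer $\ell_0$ such that
\begin{gather*}
 \|\op(A)\|\le C\sum_{i,j\le\ell_0}\eps^i\|\d_y^i\d_\xi^jA\|_{L^\infty},\\
 \|\op(A)\op(B)-\op(AB)\|\le C\eps|A||B|,\qquad
 \|\op(A)^*-\op(A^*)\|\le C\eps|A|,
\end{gather*}
where $|A|=\sum_{i,j\le\ell_0}\|\d_y^i\d_\xi^jA\|_{L^\infty}$. We fix
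$\ell=\ell_0+4$.

A \emph{two-scale symbol} is a family $A=(A_m(\xi))_{m\in\Z}$ of matrix-valued
functions. We define
\begin{equation*}
 (AB)_m(\xi)=\sum_lA_{m-l}(\xi+l)B_l(\xi),\qquad (A^*)_m(\xi)=A_{-m}(\xi+m)^* .
\end{equation*}
These are the usual product and adjoint for the infinite matrices
\begin{equation*}
 A[\eta]=\big(A_{n'-n}(\eta+n)\big)_{n',n\in\Z},\qquad|\eta|\le1/2 .
\end{equation*}
A function of $\xi$ is identified with a symbol whose only term is $m=0$. A
periodic function of $\theta$ is identified with the family of its Fourier
coefficients. We denote by $\Sy^0$ the Banach algebra with norm
$\|A\|_0=\sum_m\|A_m\|_{C_b^\ell(\R)}$, and by $\Sy^{-2}$ the Banach algebra with
norm $\|\langle\xi\rangle^2A\|_0+\|A\langle\xi\rangle^2\|_0$. Here
$\langle\xi\rangle^2=1+\xi^2$, and the products are those defined above.

Our symbols depend smoothly on a parameter $\bp$. We evaluate them at a function
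$\bp(t,y)$ with values in a compact set, all of whose derivatives are bounded
uniformly in $\eps$, and we set
\begin{equation*}
 \Op(A)=\sum_me^{imy/\eps}\op\big(A_m(\bp(t,y),\xi)\big).
\end{equation*}

\begin{lemma}\label{lem:calc}
Let $A,B$ be smooth functions of $\bp$ with values in $\Sy^0$.\\
$1.$ We have $\|\Op(A)\|\le C_1\sup_\bp\|A\|_0+O(\eps)$, with $C_1$ universal, and
\begin{equation*}
 \d_t\Op(A)=O(1),\quad \Op(A)\Op(B)=\Op(AB)+O(\eps),\quad
 \Op(A)^*=\Op(A^*)+O(\eps).
\end{equation*}
$2.$ Let $\mathcal P=\sum_{i\le2}(c_i(\bp)+\eps c_i^\eps)(\eps D_y)^i$, with
$c_i^\eps$ bounded in $C_b^\infty$, and let $p=\sum_ic_i\xi^i$. If $A$ is smooth
with values in $\Sy^{-2}$, then
\begin{equation*}
 \mathcal P\Op(A)=\Op(pA)+O(\eps),\qquad\Op(A)\mathcal P=\Op(Ap)+O(\eps).
\end{equation*}
Only $\ell_0$ derivatives in $\xi$ are needed in these estimates.
\end{lemma}

\begin{proof}
We have $A_m(y,\eps D_y)e^{ily/\eps}=e^{ily/\eps}A_m(y,\eps D_y+l)$, and a shift
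in $\xi$ does not change the norms. So the first point follows from the estimates
on $\op$, summed over $m$ and $l$. For $\mathcal P\Op(A)$, use the Leibniz rule.
For $\Op(A)\mathcal P$, move the derivatives in $\mathcal P$ to the left of the
coefficients, note that $\Op(A)(\eps D_y)^i=\Op(A\xi^i)$, and use the first
point.
\end{proof}

\section{Periodic waves and the modulation system}\label{sec:waves}

From now on $\kappa=1/k$, and we fix $R_0>1+\max_{\mathcal A}|a|$. Each smallness
condition on $\kappa$ below depends only on $f$ and $\mathcal A$. The number
$k_*$ is chosen so that all of them hold for $k\ge k_*/2$.

Equation \eqref{eq:wave} is invariant under the two rotations and the reflection
\begin{equation*}
 (\mathcal R_sU)(\theta)=e^{is_0}U(\theta+s_1-s_0),\qquad
 (\mathcal CU)(\theta)=\overline{U(-\theta)} .
\end{equation*}
The first multiplies the $n$-th Fourier coefficient by $e^{i((1-n)s_0+ns_1)}$,
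and the second conjugates it. Let $P$ be the projector onto the modes $n=0,1$,
and $Q=1-P$. The following construction is a Lyapunov--Schmidt reduction, as in
\cite{GH}.

\begin{lemma}\label{lem:waves}
For $a\in\C^2$, $|a|\le R_0$, and $\kappa$ small, there is a solution
$(\U,h)\in C^\infty(\T)\times\R^2$ to \eqref{eq:wave}--\eqref{eq:actions} which
is smooth in $(a,\kappa^2)$ up to $\kappa=0$, and has the following properties.\\
$1.$ $\U(e^{is_0}a_0,e^{is_1}a_1)=\mathcal R_s\U(a)$ and
$\U(\overline a)=\mathcal C\U(a)$. The function $h$ is smooth in
$(\rho_0,\rho_1,\kappa^2)$.\\
$2.$ If $\kappa a_0a_1=0$, then $\U=a_0+a_1e^{i\theta}$. If $\kappa=0$, then
$h_j=\d_{\rho_j}e_\infty$.\\
$3.$ $\d_{\rho_j}e=h_j$ and $\d_ke=k\langle D(D-1)\U,\U\rangle=\rho_0\rho_1g$,
where $\kappa^{-3}g$ is smooth in $(\rho_0,\rho_1,\kappa^2)$.
\end{lemma}

\begin{proof}
Write $U=a_0+a_1e^{i\theta}+U^\perp$, with $PU^\perp=0$. Multiply \eqref{eq:wave}
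by $\kappa^2$ and apply $Q$. Since $D(D-1):QH^2\to QL^2$ is invertible, the
implicit function theorem yields $U^\perp=O(\kappa^2)$ for $(a,h)$ in any given
bounded set. It is smooth in $(a,h,\kappa^2)$, with values in every $H^s(\T)$ by
elliptic regularity. By uniqueness it is equivariant under $\mathcal R_s$ and
$\mathcal C$. If $a_0a_1=0$, it is invariant under one of the rotations, hence
zero.

The remaining equations are $N_j=h_ja_j$, where $N_j$ is the $j$-th Fourier
coefficient of $f(|U|^2)U$. By equivariance,
$N_j=a_jn_j(\rho_0,\rho_1,h,\kappa^2)$ with $n_j$ real and smooth. For $\kappa=0$,
$n_j=\d_{\rho_j}e_\infty$ does not depend on $h$. So we can solve $h=n$ for small
$\kappa$.

The left hand sides in \eqref{eq:actions} are invariant, and the $j$-th one
vanishes when $a_j=0$. They therefore have the form
$\rho_j\gamma_j(\rho_0,\rho_1,\kappa^2)$, with $\gamma_j=1$ if $\kappa=0$ or if
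the other amplitude vanishes. Taking $a_j\sqrt{\gamma_j}$ as new parameters gives
\eqref{eq:actions} and the first two points. Finally, \eqref{eq:wave} and
\eqref{eq:actions} imply
\begin{equation*}
 de=h_0\,d\rho_0+h_1\,d\rho_1+k\langle D(D-1)\U,\U\rangle\,dk .
\end{equation*}
The last bracket is invariant, is quadratic in $Q\U=O(\kappa^2)$, and vanishes
when $a_0a_1=0$. This gives the third point.
\end{proof}

\begin{lemma}\label{lem:W}
For $a$ in a neighborhood of $\mathcal A$ and $\kappa$ small, the system for
$(a,v)$ deduced from \eqref{eq:W} has a symmetrizer, which is smooth in
$(a,\kappa)$ up to $\kappa=0$.
\end{lemma}

\begin{proof}
Order the unknowns as $(a_0,v_0,a_1,v_1)$. By \eqref{eq:W0}, the matrix of the
system is $\mathbb V+\mathbb H\mathbb J$, with $\nu_j=\mathcal H_{\rho_jv_j}$ and,
for $i\neq j$,
\begin{gather*}
 \mathbb J_j=\begin{pmatrix}0&a_j\\a_j&0\end{pmatrix},\qquad
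 \mathbb H_{jj}=\begin{pmatrix}\mathcal H_{v_jv_j}/(2\rho_j)&0\\
 0&2\mathcal H_{\rho_j\rho_j}\end{pmatrix},\\
 \mathbb H_{ij}=\begin{pmatrix}\mathcal H_{v_iv_j}/(2a_ia_j)&\mathcal H_{v_i\rho_j}/a_i\\
 \mathcal H_{\rho_iv_j}/a_j&2\mathcal H_{\rho_i\rho_j}\end{pmatrix}.
\end{gather*}
The matrix $\mathbb H$ is symmetric, and it is smooth since
$\d_ke=\rho_0\rho_1g$. Moreover,
$\mathbb H_{jj}=\diag(\frac12,2\d^2_{\rho_j}e_\infty)+O(\kappa^2)$ and
$\nu_1-\nu_0=k+O(\kappa^3)$. In view of \eqref{eq:D}, Lemma~\ref{lem:sym}
applies.
\end{proof}

\section{The approximate solution}\label{sec:approx}

Let $\phi_0,\phi_1$ be real functions of $(t,x)$, and set
\begin{equation*}
 h_j=-\d_t\phi_j-\frac12v_j^2,\qquad \mathcal V=v_0+kD,\qquad
 \mathcal T=\d_t+\mathcal V\d_x+\frac12(\d_x\mathcal V).
\end{equation*}
Let $\mathcal F(U)$ be the left hand side of \eqref{eq:wave} minus its right hand
side. Then $e^{i\phi_0/\eps}U(t,x,(\phi_1-\phi_0)/\eps)$ solves \eqref{eq:nls} as
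soon as
\begin{equation}\label{eq:profile}
 i\eps\mathcal TU+\frac{\eps^2}{2}\d_x^2U=\mathcal F(U).
\end{equation}
This is checked mode by mode, using
$\mathcal V^2=v_0^2(1-D)+v_1^2D+k^2D(D-1)$. We denote by $\mathcal M$ the
differential of $\mathcal F$ at $\U$. It is real linear and symmetric for
$\langle\cdot,\cdot\rangle$. By rotation invariance,
\begin{equation}\label{eq:kernel}
 \mathcal M(ir_j)=0,\quad\text{where }r_0=(1-D)\U,\quad r_1=D\U .
\end{equation}

\begin{proposition}\label{prop:approx}
Under the assumptions of Theorem~\ref{theo:main}, there exist $U^\eps$ and
$\phi_j^\eps$ which satisfy its first two points, and which solve
\eqref{eq:profile} up to a residual which is $O(\eps^\infty)$ in
$H^\infty(\R\times\T)$. These bounds also hold for all time derivatives.
\end{proposition}

\begin{proof}
\noindent{\bf First step: reduction.} We look for formal power series in $\eps$,
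denoted by $a\in\C^2$, $\phi\in\R^2$ and $Z=QZ$, such that
\begin{equation}\label{eq:eik}
 U=\U(a,k)+\eps Z,\qquad \d_t\phi_j+\frac12v_j^2+h_j(\rho_0,\rho_1,\kappa^2)=0 .
\end{equation}
Writing $\mathcal F(\U+\eps Z)=\eps\mathcal MZ+\eps^2\mathcal Q$, we see that
\eqref{eq:profile} becomes
\begin{equation}\label{eq:MZ}
 \mathcal MZ=i\mathcal T\U+\eps G,\qquad
 G=i\mathcal TZ+\frac12\d_x^2(\U+\eps Z)-\mathcal Q .
\end{equation}
For small $\kappa$, the operator $Q\mathcal MQ$ is invertible on the range of $Q$,
its inverse is $O(\kappa^2)$, and this inverse preserves smoothness in $\theta$.
Let
\begin{equation*}
 \Pi=P-P\mathcal M(Q\mathcal MQ)^{-1}Q=P+O(\kappa^2).
\end{equation*}
Then \eqref{eq:MZ} is equivalent to
\begin{equation}\label{eq:LS}
 Z=(Q\mathcal MQ)^{-1}Q(i\mathcal T\U+\eps G),\qquad\Pi(i\mathcal T\U+\eps G)=0 .
\end{equation}
In $\mathcal T\U$, we replace $\d_tk$ by its value given by \eqref{eq:eik}. The
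coefficient of $\d_ta$ in the second equation is $\Pi\,i\,d_a\U=i(I+O(\kappa^2))$,
which is invertible. So this equation, together with the derivative in $x$ of
\eqref{eq:eik}, forms a system for $\bq=(a,v)\in\C^2\times\R^2$:
\begin{equation}\label{eq:red}
 \d_t\bq+A(\bq)\d_x\bq=\eps B(\bq)G,
\end{equation}
with $A$ and $B$ smooth. The whole problem is invariant under constant rotations,
and under
\begin{equation}\label{eq:parity}
 (\eps,a,\phi,Z)\mapsto(-\eps,\overline a,\phi,-\mathcal CZ).
\end{equation}

\noindent{\bf Second step: hyperbolicity.} Let $a$ be real. By
\eqref{eq:parity}, $A(\bq)$ is block diagonal, with one block for $(\RE a,v)$ and
one for $\IM a$. To identify the first block, take $\eps=0$ in \eqref{eq:MZ}, and
take the scalar product with $ir_j$. By \eqref{eq:kernel}, we get
\begin{equation*}
 \d_t\langle r_j,\U\rangle+\d_x\langle\mathcal Vr_j,\U\rangle=0 .
\end{equation*}
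By Lemma~\ref{lem:waves}, $\langle r_j,\U\rangle=\rho_j$ and
$\langle\mathcal Vr_j,\U\rangle=\rho_j\tilde v_j$. So the first block is the
matrix of \eqref{eq:W} when $a_0a_1\ne0$, hence everywhere by continuity. The
second block is
\begin{equation*}
 (\Pi\,i\,d_a\U)^{-1}\Pi\,i\,\mathcal V\,d_a\U
 =v_0I+k\left(\diag(0,1)+O(\kappa^2)\right),
\end{equation*}
restricted to imaginary vectors. Its eigenvalues are real and distinct. Together
with Lemma~\ref{lem:W}, this shows that $A(\bq)$ has a smooth symmetrizer for $a$
real and close to $\mathcal A$.

\noindent{\bf Third step: the correctors.} Denote by an exponent $(n)$ the
coefficient of $\eps^n$. We take for $(a^{(0)},\phi^{(0)})$ the given solution to
\eqref{eq:W}, and \eqref{eq:LS} gives $Z^{(0)}$. For $n\ge1$, $\bq^{(n)}$ solves
the linearization of \eqref{eq:red}, with a source in
$C^\infty([0,T];H^\infty)$ which depends on the terms of order less than $n$. We
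solve this symmetrizable system with zero initial data. Then \eqref{eq:eik} gives
$\phi^{(n)}$, with $\phi^{(n)}(0)=0$, and \eqref{eq:LS} gives $Z^{(n)}$. The formal
solution is unique, so it is invariant under \eqref{eq:parity}. In particular,
$\phi^{(1)}=0$.

\noindent{\bf Fourth step: supports.} Let $\mathcal O_1$ be the union of the
integral curves of $\d_t+\tilde v_1^{(0)}\d_x$ which start outside
$\supp a_1^{(0)}(0)$. By \eqref{eq:W}, its section at time $t$ is the complement
of $\supp a_1^{(0)}(t)$. We claim that $a_1^{(n)}=0$ and $Z^{(n)}=0$ on
$\mathcal O_1$ for all $n$.

For $n=0$, $\U=a_0^{(0)}$ does not depend on $\theta$ there, so $Z^{(0)}=0$. Assume
that the claim holds at all orders less than $n$. Then, on $\mathcal O_1$ and
modulo $\eps^n$, $G$ does not depend on $\theta$, and it contributes only to the
equation for $a_0$ in \eqref{eq:red}. By rotation invariance, the left hand side
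of the equation for $a_1$ vanishes when $a_1\equiv0$, and its linearization there
is a complex linear operator acting on the variation of $a_1$ alone. On real
functions, this operator is given by \eqref{eq:W}. Hence
\begin{equation*}
 \Big(\d_t+\tilde v_1^{(0)}\d_x+\frac12\d_x\tilde v_1^{(0)}\Big)a_1^{(n)}=0
 \quad\text{on }\mathcal O_1,
\end{equation*}
and $a_1^{(n)}=0$ there. Now $i\mathcal T\U+\eps G$ does not depend on $\theta$,
modulo $\eps^{n+1}$, so $Z^{(n)}=0$ by \eqref{eq:LS}. The same argument applies to
$a_0$ on the analogous set $\mathcal O_0$, with multiples of $e^{i\theta}$ in place
of constants.

We sum the series for $a$, $\phi$ and $Z$ by Borel's method, that is, we multiply
the $n$-th term by a suitable cutoff in $\eps$. This defines $a^\eps$,
$\phi^\eps$, $Z^\eps$ and $U^\eps=\U(a^\eps,k^\eps)+\eps Z^\eps$, with a residual
$O(\eps^\infty)$. On $\mathcal O_0\cup\mathcal O_1$ we have
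$U^\eps=a_0^\eps+a_1^\eps e^{i\theta}$. If $a_0^{(0)}a_1^{(0)}\equiv0$ at time $t$,
the section of this set is dense, and the second point of
Theorem~\ref{theo:main} follows.
\end{proof}

\section{Normal form for the linearized operator}\label{sec:normal}

In this section, $\bp=(a,\kappa)$ is a parameter, with $a\in\R^2$ and
$|a|\le R_0$. Let
\begin{equation*}
 f_1(u)=f(|u|^2)+f'(|u|^2)|u|^2,\qquad f_2(u)=f'(|u|^2)u^2 .
\end{equation*}
After division by $k^2$, the linearized operator, acting on a perturbation and its
conjugate, has the two-scale symbol $L=\Lambda+\kappa^2V$, where
\begin{gather*}
 \Lambda=\diag(\Omega(\xi),-\Omega(-\xi)),\qquad
 \Omega(\xi)=\omega(\xi)-\kappa^2\left(h_0(1-\xi)+h_1\xi\right),\\
 V=\begin{pmatrix}f_1(\U)&f_2(\U)\\-\overline{f_2(\U)}&-f_1(\U)\end{pmatrix}
 \in\Sy^0 .
\end{gather*}
The rows and columns of $L[\eta]$ are indexed by $(n,\pm)$, $n\in\Z$. We write
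$\sigma=\diag(1,-1)$, and we denote by $\mathsf J$ the permutation
$(n,+)\leftrightarrow(-n,-)$. We denote by $\mathsf D_s$ the diagonal matrix
which equals $e^{i((1-n)s_0+ns_1)}$ at $(n,+)$ and the conjugate number at
$(-n,-)$. By Lemma~\ref{lem:waves}, $L$ has the following symmetries.
\begin{itemize}
\item[(S1)] $L[\eta]$ is real, and $\sigma L[\eta]$ is symmetric.
\item[(S2)] $\mathsf JL[\eta]\mathsf J=-L[-\eta]$.
\item[(S3)] If $(e^{is_0}a_0,e^{is_1}a_1)$ is real, then replacing $a$ by this
vector conjugates $L[\eta]$ by $\mathsf D_s$.
\end{itemize}
Note that (S3) applies with $s_j=\pi$, and with any $s_j$ when $a_j=0$. The
resonant indices are
\begin{equation*}
 \B=\{(0,+),(1,+),(0,-),(-1,-)\}.
\end{equation*}
We fix an even function $\chi\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$.

\begin{lemma}\label{lem:nf}
Let $0<\delta\le1/16$. For $\kappa$ small, depending on $\delta$, there exist
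$K\in\Sy^{-2}$ and $W\in\Sy^0$, smooth in $(a,\kappa^2)$ and vanishing for
$\kappa=0$, such that $Le^K=e^K(\Lambda+W)$ and the following holds for
$|\eta|\le1/2$.\\
$1.$ If $|\eta|\le1/8$, then $W[\eta]$ does not couple $\B$ with its
complement.\\
$2.$ An entry of $W[\eta]$ between indices of opposite signs is zero, unless both
indices belong to $\B$ and $|\eta|\le2\delta$.\\
$3.$ For $|\eta|\le\delta$, $W=\kappa^2V+O(\kappa^4)$ on $\B\times\B$.\\
$4.$ $W$ satisfies {\rm(S1)--(S3)}. The symbol $K$ is real and satisfies
{\rm(S3)}, and $\mathsf JK[\eta]\mathsf J=K[-\eta]$.
\end{lemma}

\begin{proof}
To each entry we assign a weight $\mu(\eta)$. If the two indices have opposite
signs, $\mu=\chi(\eta/\delta)$ when both are in $\B$, and $\mu=0$ otherwise. If
they have the same sign, $\mu=1-\chi(8\eta)$ when exactly one of them is in $\B$,
and $\mu=1$ otherwise. For $|\eta|\ge1/4$, the weight depends only on the signs.
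So it defines functions of $\xi\in\R$, which are bounded in $C^\ell$ uniformly in
$m$.

Let $\Lambda_0=\diag(\lambda_+,\lambda_-)$, with
$\lambda_\pm(\xi)=\pm\omega(\pm\xi)$, be the value of $\Lambda$ for $\kappa=0$. The
map $K\mapsto[\Lambda_0,K]$ multiplies the entry $(\varsigma',\varsigma)$ of
$K_m(\xi)$ by $d=\lambda_{\varsigma'}(\xi+m)-\lambda_\varsigma(\xi)$. Where
$\mu\ne1$, we have
\begin{equation*}
 |d|\ge c_\delta\left(\langle\xi\rangle^2+\langle\xi+m\rangle^2\right).
\end{equation*}
For opposite signs, this follows from \eqref{eq:res}: the zeroes of $d$
correspond to $\B\times\B$ and $\eta=0$. For equal signs, we have $|\eta|\le1/4$.
One of the two values of $\omega$ is then at most $5/32$ in modulus, while the
other is at least $21/32$ and grows quadratically. Therefore, the entrywise
multiplication $\Gamma$ by $(1-\mu)/d$ is bounded from $\Sy^0$ to $\Sy^{-2}$.

For $K\in\Sy^{-2}$, we have $e^{-K}Le^K=\Lambda+[\Lambda_0,K]+W'(K)$, with
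\begin{equation*}
 W'(K)=\int_0^1e^{-rK}[\Lambda,K]e^{rK}dr-[\Lambda_0,K]+\kappa^2e^{-K}Ve^K .
\end{equation*}
This is a smooth function of $(K,a,\kappa^2)$ with values in $\Sy^0$, and
$W'(K)-\kappa^2V$ is bounded by $C(\|K\|^2+\kappa^2\|K\|)$. By the contraction
principle, the equation $K=-\Gamma W'(K)$ has a unique small solution, which is
smooth and is $O(\kappa^2)$. Then $W=[\Lambda_0,K]+W'(K)$ is the entrywise product
of $\mu$ and $W'(K)$. The first three points follow.

Suppose that $K$ has the properties listed in the last point, and that $\sigma K$
is antisymmetric. Then $(e^K)^*\sigma e^K=\sigma$, and $W'(K)$ satisfies
(S1)--(S3). The weight $\mu$ is invariant under transposition and under
$(\mathsf J,\eta\mapsto-\eta)$, while $d$ changes sign under each of these
operations. So $\Gamma W'(K)$ has the same properties as $K$, and they pass to
the fixed point.
\end{proof}

We now treat the resonant indices. Let $\br_j$ be the sequence of Fourier
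coefficients of $(r_j,-\overline r_j)$. By \eqref{eq:kernel}, $L[0]\br_j=0$. Also,
$\mathsf J\br_j=-\br_j$. We identify $\C^\B$ with a subspace of
$\ell^2(\Z;\C^2)$.

\begin{lemma}\label{lem:lift}
There is $\delta_0\in(0,1/16]$ such that the following holds, where $K$ is given
by Lemma~\ref{lem:nf} with $\delta=\delta_0$. For $a$ near $\mathcal A$,
$\kappa>0$ small and $|\eta|\le\delta_0$, there exist a real $6\times6$ matrix
$\mathbb A$, a symmetrizer $S$ of $\mathbb A$, and a linear map
$E:\C^\B\times\C^2\to\ell^2(\Z;\C^2)$, such that $E(z,0)=e^K[\eta]z$ and
\begin{equation}\label{eq:lift}
 k^2L[\eta]\widehat E=\eta\,\widehat E\,\mathbb A\quad(\eta\ne0),\qquad
 \widehat E(z,\zeta):=E(z,\zeta)+\frac{\kappa^{1/2}}{\eta}\sum_j\zeta_j\br_j .
\end{equation}
They are smooth in $\bp$, and of class $C^{\ell-2}$ in $\eta$, including at
$\eta=0$. The components $E_n$ of $E$ satisfy
$\sum_n\langle n\rangle^2\|E_n\|_{C^{\ell-2}}<\infty$, and so do their
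derivatives in $\bp$.
\end{lemma}

\begin{proof}
Let $\delta_0\le1/16$, to be fixed below. Let $N(\eta)$ be the restriction of
$(\Lambda+W)[\eta]$ to $\C^\B$, which is an invariant subspace. Write the
components $(j,+)$ and $(-j,-)$ as $p_j+q_j$ and $p_j-q_j$, and let
$\mathbf e_{q_j}$ be the basis vector corresponding to $q_j$. In these
coordinates, $\sigma$ exchanges $p_j$ and $q_j$, and $\mathsf J$ changes the sign
of $q_j$. By (S1) and (S2), $H=\sigma N$ is real and symmetric, its $pp$ and $qq$
entries are even in $\eta$, and its $pq$ entries are odd.

\noindent{\bf First step: the kernel.} The vector $e^{-K}[0]\br_j$ lies in the
kernel of $(\Lambda+W)[0]$. Outside $\B$, the diagonal entries of $\Lambda_0[0]$
have modulus at least $1$ and grow quadratically. So for small $\kappa$, this
vector belongs to $\C^\B$. It is odd under $\mathsf J$, so it has only $q$
components. By (S3), its $q_i$ component is odd in $a_i$. For $\kappa=0$, it
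equals $a_j\mathbf e_{q_j}$. Hence
\begin{equation}\label{eq:cij}
 e^{-K}[0]\br_j=\sum_ic_{ji}\,a_i\mathbf e_{q_i},\qquad (c_{ji})=I+O(\kappa^2),
\end{equation}
with $c_{ji}$ smooth. It follows that $a_iH(0)\mathbf e_{q_i}=0$. By continuity,
the $qq$ entries of $H(0)$ vanish for all $a$. Since they are even in $\eta$, they
are divisible by $\eta^2$.

\noindent{\bf Second step: structure of $H$.} By (S3), the entries which couple
the indices $j=0$ and $j=1$ are odd in $a_0$ and in $a_1$, and the other entries
are even in both. The difference $H_{p_jp_j}-H_{q_jq_j}$ is twice the entry of $W$
between $(j,+)$ and $(-j,-)$. It vanishes when $a_j=0$, by (S3) again. Since $W$
vanishes for $\kappa=0$, we obtain, for $i\ne j$,
\begin{align*}
 H_{q_jq_j}&=\eta^2m_j,&
 H_{p_jp_j}&=\eta^2m_j+\kappa^2a_j^2G_{jj},&
 H_{p_jq_j}&=\eta\nu_j,\\
 H_{q_0q_1}&=\eta^2\kappa^2a_0a_1\beta,&
 H_{p_0p_1}&=\kappa^2a_0a_1G_{01},&
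 H_{p_iq_j}&=\eta\kappa^2a_0a_1\beta_{ij}.
\end{align*}
All the new coefficients are smooth in $(a,\kappa^2)$, and $C^{\ell-2}$ in $\eta$.

For $\kappa=0$, the form of $\omega$ gives $m_j=1/2$, $\nu_0=-1/2$ and
$\nu_1=1/2$. Moreover, for $\kappa=0$, $V$ acts on $\C^\B$ as the linearization of
the map $a\mapsto(a_j\d_{\rho_j}e_\infty)_j$. By the third point of
Lemma~\ref{lem:nf}, we infer
\begin{equation*}
 G_{ij}=2\,\d_{\rho_i}\d_{\rho_j}e_\infty\quad\text{for }\kappa=0,\qquad i,j\in\{0,1\}.
\end{equation*}
Now let $\mathbb P(p,q)=(\eta p_j,\eta q_j,\kappa a_jp_j)_{j=0,1}\in\C^6$. The
above formulas mean that
\begin{equation*}
 N=\eta\,\mathbb V+\sigma\,\mathbb P^T\mathbb H\,\mathbb P .
\end{equation*}
Here $\mathbb V$ is the multiplication by $\nu_j$ on the variables of index $j$.
The matrix $\mathbb H$ is symmetric, with diagonal blocks
$\diag(m_j,m_j,G_{jj})$. Its other nonzero entries are $G_{01}$,
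$\kappa a_j\beta_{ij}$ and $\kappa^2a_0a_1\beta$. A direct computation gives
\begin{equation*}
 \mathbb P\sigma\mathbb P^T=\eta\,\mathbb J,\qquad
 \mathbb J_j=\begin{pmatrix}0&\eta&0\\ \eta&0&\kappa a_j\\0&\kappa a_j&0\end{pmatrix}.
\end{equation*}
For $\kappa=0$, $\mathbb H$ depends neither on $\eta$ nor on $\delta_0$, and its
diagonal blocks are positive by \eqref{eq:D}. So we may fix $\delta_0$, and then
take $\kappa$ small, in such a way that Lemma~\ref{lem:sym} applies to
$\mathbb V+\mathbb H\mathbb J$.

\noindent{\bf Third step: the lift.} Let $M=\eta^{-1}\sigma\mathbb P^T$. It maps
$(z_{1,j},z_{2,j},z_{3,j})_{j=0,1}$ to
\begin{equation*}
 p_j=z_{2,j},\qquad q_j=z_{1,j}+\frac{\kappa a_j}{\eta}z_{3,j},
\end{equation*}
and it satisfies $NM=\eta M(\mathbb V+\mathbb H\mathbb J)$. We make a linear
change of variables on $\C^6$. Let $z\in\C^\B$ be the vector with coordinates
$p_j=z_{2,j}$ and $q_j=z_{1,j}$, and define $\zeta\in\C^2$ by
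$\kappa z_{3,i}=\kappa^{1/2}\sum_jc_{ji}\zeta_j$. We let $\widehat E$ and
$\mathbb A$ be the expressions of $e^K[\eta]M$ and
$k^2(\mathbb V+\mathbb H\mathbb J)$ in the variables $(z,\zeta)$. By
\eqref{eq:cij}, we obtain \eqref{eq:lift} with
\begin{equation*}
 E(z,\zeta)=e^K[\eta]z+\frac{e^K[\eta]-e^K[0]}{\eta}
 \sum_i\kappa a_iz_{3,i}\mathbf e_{q_i}.
\end{equation*}
This is regular at $\eta=0$, and has the required decay because
$e^K-I\in\Sy^{-2}$.
\end{proof}

\section{The linear estimate}\label{sec:fundamental}

Let $\uapp$ be given by Proposition~\ref{prop:approx}. From now on, the constants
may depend on the solution to \eqref{eq:W}, but not on $\eps$.

\begin{proposition}\label{prop:lin}
There exist $\eps_0,C>0$ such that for $\eps\le\eps_0$ and $G\in L^1([0,T];L^2)$,
every solution $w\in C([0,T];L^2)$ to
\begin{equation}\label{eq:lin}
 i\eps\d_tw+\frac{\eps^2}{2}\d_x^2w-f_1(\uapp)w-f_2(\uapp)\overline w=\eps G
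\end{equation}
satisfies
\begin{equation*}
 \|w(t)\|_{L^2}\le\frac C\eps\Big(\|w(0)\|_{L^2}+\int_0^t\|G(t')\|_{L^2}dt'\Big),
 \quad\forall t\in[0,T].
\end{equation*}
\end{proposition}

\begin{proof}
\noindent{\bf First step: change of variables.} The map
$x\mapsto y=(\phi_1^\eps-\phi_0^\eps)(t,x)$ is a diffeomorphism of $\R$, with
derivative $k^\eps$. Set
\begin{equation*}
 w(t,x)=e^{i\phi_0^\eps/\eps}(k^\eps)^{1/2}\,\tilde w(t,y),\qquad
 \bw=(\tilde w,\overline{\tilde w}).
\end{equation*}
The map $w\mapsto\tilde w$ is unitary. Let $\bp(t,y)$ be the value at $(t,x)$ of
$(a,\kappa)$, for the given solution to \eqref{eq:W}. Then \eqref{eq:lin} becomes
\begin{equation}\label{eq:liny}
 i\eps\d_t\bw-\mathcal L\bw=\eps\mathbf G,\qquad
 \mathcal L=\mathcal P+\Op(V)+O(\eps).
\end{equation}
The diagonal operator $\mathcal P$ comes from the free Schr\"odinger equation, so
it generates a unitary propagator. It has the form described in
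Lemma~\ref{lem:calc}, with symbol $k^2\Lambda$, since
\begin{equation*}
 \frac12(v_0+k\xi)^2+(1-\xi)\d_t\phi_0+\xi\d_t\phi_1=k^2\Omega(\xi).
\end{equation*}
We solve \eqref{eq:liny} in $L^2(\R;\C^2)$, without imposing that the two
components be conjugate.

The profiles $\mathcal R_sU^\eps$ also solve \eqref{eq:profile} up to
$O(\eps^\infty)$. Differentiating in $s$, we find that
\begin{equation}\label{eq:zero}
 (i\eps\d_t-\mathcal L)\br_j^\eps=O(\eps^\infty)\quad\text{in }L^\infty,
\end{equation}
where $\br_j^\eps=(k^\eps)^{-1/2}(r_j^\eps,-\overline{r_j^\eps})$, and
$r_0^\eps=(1-D)U^\eps$, $r_1^\eps=DU^\eps$ are evaluated at $\theta=y/\eps$.

We now construct two families of approximate solutions to \eqref{eq:liny}. Let
$\chi_*(\eta)=\chi(4\eta/\delta_0)$.

\noindent{\bf Second step: non-resonant modes.} Let $K'$ and $W$ be given by
Lemma~\ref{lem:nf} with $\delta=\delta_0/8$. Let $W^{\rm d}$ be the part of $W$
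which couples indices of the same sign. By (S1), it is a self-adjoint symbol. Let
$\Xi$ be the diagonal symbol such that $\Xi[\eta]$ equals $1-\chi_*(\eta)$ on $\B$,
and $1$ elsewhere. By the second point of Lemma~\ref{lem:nf},
$W\Xi=W^{\rm d}\Xi$. By the first point, $\Xi$ commutes with $W^{\rm d}$. Hence
\begin{equation*}
 L\,e^{K'}\Xi=e^{K'}\Xi\,(\Lambda+W^{\rm d}),\qquad e^{K'}\Xi-I\in\Sy^{-2}.
\end{equation*}
Define
\begin{equation*}
 \mathcal E_1=\Op(e^{K'}\Xi),\qquad
 \mathcal G_1=\mathcal P+\frac12\left(\Op(k^2W^{\rm d})+\Op(k^2W^{\rm d})^*\right).
\end{equation*}
The equation $i\eps\d_t\mathbf b=\mathcal G_1\mathbf b$ preserves the $L^2$ norm.
By Lemma~\ref{lem:calc},
\begin{equation}\label{eq:def1}
 i\eps\d_t\mathcal E_1+\mathcal E_1\mathcal G_1-\mathcal L\mathcal E_1=O(\eps).
\end{equation}

\noindent{\bf Third step: resonant modes.} Let $K$, $E$, $\mathbb A$ and $S$ be
given by Lemma~\ref{lem:lift}. Let $\tilde\chi(\eta)=\chi(2\eta/\delta_0)$, which
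equals $1$ on the support of $\chi_*$. Denote by $\mathbb A'$ the first four rows
of $\mathbb A$, and by $\mathbb A''$ the last two. For
$(z,\psi)\in L^2(\R;\C^4)\times H^1(\R;\C^2)$, we set $\zeta=D_y\psi$ and consider
\begin{equation}\label{eq:aux}
 i\eps\d_tz=\op(\eta\tilde\chi\mathbb A')(z,\zeta),\qquad
 i\d_t\psi=\op(\tilde\chi\mathbb A'')(z,\zeta),
\end{equation}
where $\eta$ is the variable dual to $y$. We write this system as
$i\eps\d_t(z,\psi)=\mathcal G_2(z,\psi)$. Applying $\eps D_y$ to the second
equation, we get
\begin{equation*}
 i\eps\d_t(z,\zeta)=\left(\op(\eta\tilde\chi\mathbb A)+O(\eps)\right)(z,\zeta).
\end{equation*}
Extend $S$ from the support of $\tilde\chi$ to all $\eta\in\R$ as a uniformly
positive symbol, and let $\Sigma=S^{1/2}$. The matrix
$\Sigma\,\eta\tilde\chi\mathbb A\,\Sigma^{-1}$ is symmetric. So for small $\eps$,
$\|\op(\Sigma)(z,\zeta)\|_{L^2}^2$ is equivalent to $\|(z,\zeta)\|_{L^2}^2$, and
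its time derivative is bounded by $C\|(z,\zeta)\|_{L^2}^2$. Also,
$\|\d_t\psi\|_{L^2}\le C\|(z,\zeta)\|_{L^2}$. Therefore, the propagator of
\eqref{eq:aux} is bounded on $L^2\times H^1$, uniformly in $\eps$.

With $\tilde\psi=\chi_*(\eps D_y)\psi$, we define
\begin{equation*}
 \mathcal E_2(z,\psi)=\Op(\chi_*E)(z,\zeta)+\frac1\eps\sum_j\tilde\psi_j\br_j^\eps,
\end{equation*}
where $\chi_*E$ stands for the two-scale symbol $(\chi_*E_n)_n$. The norm of
$\mathcal E_2$ is $O(1/\eps)$. We compute
$(i\eps\d_t-\mathcal L)\mathcal E_2(z,\psi)$, with the time derivatives given by
\eqref{eq:aux}, and modulo terms bounded in $L^2$ by
$C\eps\|(z,\psi)\|_{L^2\times H^1}$. By Lemma~\ref{lem:calc}, the first term of
$\mathcal E_2$ contributes
\begin{equation*}
 \Op\left(\chi_*\big(\eta E\mathbb A-k^2L[\eta]E\big)\right)(z,\zeta).
\end{equation*}
By \eqref{eq:zero}, the second term contributes
\begin{equation*}
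 \sum_j\Big(i(\d_t\tilde\psi_j)\br_j^\eps
 -\frac1\eps[\mathcal P,\tilde\psi_j]\br_j^\eps\Big).
\end{equation*}
The singular factor $1/\eps$ disappears here. Indeed, for
$\mathcal P=c_2(\eps D_y)^2+c_1\eps D_y+c_0$,
\begin{equation*}
 \frac1\eps[\mathcal P,\tilde\psi_j]\br_j^\eps
 =(D_y\tilde\psi_j)(2c_2\,\eps D_y+c_1)\br_j^\eps
 +(\eps D_y^2\tilde\psi_j)\,c_2\br_j^\eps .
\end{equation*}
Up to $O(\eps)$, this is the operator with symbol
$\chi_*\kappa^{1/2}\eta^{-1}k^2(\Lambda[\eta]-\Lambda[0])\br_j$, applied to
$\zeta_j$. Since $V[\eta]$ does not depend on $\eta$ and $L[0]\br_j=0$, we have
$(\Lambda[\eta]-\Lambda[0])\br_j=L[\eta]\br_j$. Next, by \eqref{eq:aux},
$i\d_t\tilde\psi=\op(\chi_*\mathbb A'')(z,\zeta)$ up to $O(\eps)$. The sum of all
the contributions thus has the symbol
$\chi_*(\eta\widehat E\mathbb A-k^2L[\eta]\widehat E)$, which is zero by
\eqref{eq:lift}. We have proved that
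\begin{equation}\label{eq:def2}
 i\eps\d_t\mathcal E_2+\mathcal E_2\mathcal G_2-\mathcal L\mathcal E_2=O(\eps),
 \quad\text{from }L^2\times H^1\text{ to }L^2 .
\end{equation}

\noindent{\bf Fourth step: conclusion.} On the space $\mathcal X$ of triples
$\mathbf z=(\mathbf b,z,\psi)\in L^2\times L^2\times H^1$, let
$\mathcal G=\diag(\mathcal G_1,\mathcal G_2)$ and
$\mathcal E\mathbf z=\mathcal E_1\mathbf b+\mathcal E_2(z,\psi)$. By
\eqref{eq:def1} and \eqref{eq:def2},
\begin{equation*}
 i\eps\d_t\mathcal E+\mathcal E\mathcal G-\mathcal L\mathcal E=\eps\mathcal D,
\end{equation*}
with $\mathcal D:\mathcal X\to L^2$ uniformly bounded. Define
$\mathcal I_0:L^2\to\mathcal X$ by
\begin{equation*}
 \mathcal I_0\bw=\left(\bw,\ (e^{-iny/\eps}\bw_\varsigma)_{(n,\varsigma)\in\B},\ 0\right).
\end{equation*}
Since $E(z,0)=e^K[\eta]z$, we have
$\mathcal E\mathcal I_0=\Op(e^{K'}\Xi+e^K(I-\Xi))$. This symbol is $I+O(\kappa^2)$
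in $\Sy^0$. By Lemma~\ref{lem:calc}, $\|\mathcal E\mathcal I_0-I\|\le1/2$ if $k_*$
is large, in terms of $f$ and $\mathcal A$ only, and $\eps$ is small. Thus
$\mathcal I=\mathcal I_0(\mathcal E\mathcal I_0)^{-1}$ is uniformly bounded, and
$\mathcal E\mathcal I=I$.

Let $\mathbf z$ solve
\begin{equation*}
 i\eps\d_t\mathbf z=\mathcal G\mathbf z+\eps\,\mathcal I(\mathbf G-\mathcal D\mathbf z),
 \qquad\mathbf z(0)=\mathcal I\bw(0).
\end{equation*}
The propagator of $\mathcal G$ is uniformly bounded, so Duhamel's formula and
Gronwall's lemma give
\begin{equation*}
 \|\mathbf z(t)\|_{\mathcal X}\le
 C\Big(\|\bw(0)\|_{L^2}+\int_0^t\|\mathbf G(t')\|_{L^2}dt'\Big).
\end{equation*}
By construction, $\mathcal E\mathbf z$ solves \eqref{eq:liny} with initial value
$\bw(0)$. By uniqueness in $C([0,T];L^2)$, $\bw=\mathcal E\mathbf z$. Since
$\|\mathcal E\|\le C/\eps$, the proposition follows.
\end{proof}

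\section{End of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The first two points are contained in Proposition~\ref{prop:approx}. For an
integer $s\ge1$, set
\begin{equation*}
 \|w\|_{(s)}=\sum_{j\le s}\|(\eps^3\d_x)^jw\|_{L^2},\quad\text{so that}\quad
 \|w\|_{L^\infty}\le\eps^{-3/2}\|w\|_{(1)} .
\end{equation*}
For $j\ge1$, the coefficients of \eqref{eq:lin} become $O(\eps^2)$ under
$(\eps^3\d_x)^j$. So applying this operator to \eqref{eq:lin} adds to $G$ a term
bounded in $L^2$ by $C\eps\|w\|_{(j-1)}$. By Proposition~\ref{prop:lin},
\begin{equation}\label{eq:Hs}
 \|w(t)\|_{(s)}\le\frac{C_s}{\eps}\Big(\|w(0)\|_{(s)}
 +\int_0^t\big(\|G\|_{(s)}+\eps\|w\|_{(s)}\big)dt'\Big).
\end{equation}

The equation for $w=u^\eps-\uapp$ is locally well posed in $H^s$, and its solution
can be continued as long as it is bounded in $L^\infty$. It has the form
\eqref{eq:lin}, where $\eps G$ is the sum of a term which is at least quadratic in
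$w$, and of a residual which is $O(\eps^\infty)$ in $H^s$. As long as
$\|w\|_{L^\infty}\le\eps^2$, the Moser estimates in the variable $x/\eps^3$ give
\begin{equation*}
 \|G\|_{(s)}\le\frac{C_s}{\eps}\|w\|_{L^\infty}\|w\|_{(s)}+O(\eps^\infty)
 \le C_s\eps\|w\|_{(s)}+O(\eps^\infty).
\end{equation*}
By \eqref{eq:Hs} and Gronwall's lemma,
\begin{equation}\label{eq:final}
 \|w(t)\|_{(s)}\le\frac{C_s}{\eps}\|w(0)\|_{(s)}+O(\eps^\infty).
\end{equation}
With $s=1$, we get $\|w\|_{(1)}\le C\eps^4$ and $\|w\|_{L^\infty}\le C\eps^{5/2}$.
For small $\eps$, a continuity argument shows that the solution exists on $[0,T]$,
and that \eqref{eq:final} holds there. The third point follows from
\eqref{eq:final} and the first point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obs}]
By \eqref{eq:final}, $\|\eps\d_xw\|_{L^2}=O(\eps^2)$. So up to $O(\eps)$ in
$L^1_{\rm loc}$, $\rho^\eps$ and $J^\eps$ are equal to $|\U|^2$ and
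$\RE(\overline\U\,\mathcal V\U)$, evaluated at $\theta=(\phi_1-\phi_0)/\eps$. By
\eqref{eq:actions}, the averages of these functions in $\theta$ are $\rho_0+\rho_1$
and $\rho_0v_0+\rho_1v_1$. Since $k\ge k_*$, an integration by parts shows that
the oscillating parts contribute $O(\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:collision}]
By continuity, \eqref{eq:D} holds on a compact neighborhood $\mathcal A$ of the
given rectangle. Set $\tau=ct$, $v_0=-c+\hat v_0$, $v_1=c+\hat v_1$, and
$\hat\bq=(a_0,\hat v_0,a_1,\hat v_1)$. Then \eqref{eq:W} yields
\begin{equation*}
 \d_\tau\hat\bq+\Big(\diag(-1,-1,1,1)+\frac1cA_1\big(\hat\bq,1/c\big)\Big)\d_x\hat\bq=0 .
\end{equation*}
The matrix $A_1$, and the symmetrizer from Lemma~\ref{lem:W}, are smooth up to
$1/c=0$. For $1/c=0$ the system is linear, and its solution is obtained by
translating the data. The difference between the two solutions solves a
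symmetrizable system with zero data and a source of size $O(1/c)$. By the $H^3$
energy estimate, for large $c$ the solution exists for $\tau\in[0,b]$, and this
difference is $O(1/c)$ in $H^3$. In particular, $a\in\mathcal A$ and
$k=2c+O(1)\ge k_*$.

Theorem~\ref{theo:main} thus applies, and $\uapp(0)$ is equal to \eqref{eq:ci} by
its first two points. The supports of $a_0$ and $a_1$ are transported with the
velocities $-c+O(1)$ and $c+O(1)$. For large $c$, they are contained in $(-b,0)$
and $(0,b)$, respectively, at time $T=b/c$. We conclude with the last two points
of the theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
All the functions are taken at $t=0$, and we write
$\vartheta=\phi_1-\phi_0$ and $u_0^\eps=\uapp(0)$. By Lemma~\ref{lem:waves},
\begin{equation*}
 \d_\theta|\U|^2=a_0a_1\left(-2\sin\theta+O(\kappa^2)\right),
\end{equation*}
where the remainder is estimated in $C^1(\T)$. So for $k_*$ large, the open set
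$\{\d_\theta f(|\U|^2)\ne0\}$ has full measure in $\R\times\T$. Given $\delta>0$,
choose a smooth function $\gamma$, compactly supported in this set, such that
$\|(1-\gamma)\U\|_{L^2(\R\times\T)}\le\delta$. Let
$B=\gamma(x,\vartheta/\eps)u_0^\eps$. By averaging,
\begin{equation*}
 \limsup_{\eps\to0}\|u_0^\eps-B\|_{L^2}\le\delta .
\end{equation*}
Since $X_\eps^{\Dt}$ is unitary, it suffices to prove that
$X_\eps^{\Dt}(Be^{-i\Dt\Phi/\eps})\to0$ in $L^2(-R,R)$, where
$\Phi=f(|u_0^\eps|^2)$.

On the support of $B$ and for small $\eps$, $|\eps\d_x\Phi|$ is bounded below,
while $B$, $\eps\d_xB$ and $\eps^2\d_x^2\Phi$ are bounded. Hence
\begin{equation*}
 Be^{-i\Dt\Phi/\eps}=\frac{\eps^2}{\Dt}\d_xG_1+\frac\eps\Dt G_2,\qquad
 G_1=\frac{iB}{\eps\d_x\Phi}e^{-i\Dt\Phi/\eps},
\end{equation*}
where $G_1$ and $G_2$ are bounded, and supported in a fixed compact set. The
identity
\begin{equation*}
 i\eps t\,\d_xX_\eps^tG_1=X_\eps^t(xG_1)-xX_\eps^tG_1
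\end{equation*}
shows that $\eps\,\d_xX_\eps^{\Dt}G_1$ is bounded in $L^2(-R,R)$. Therefore,
$X_\eps^{\Dt}(Be^{-i\Dt\Phi/\eps})=O(\eps)$ in $L^2(-R,R)$.
\end{proof}

\end{document}
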